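\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathsf M}
\newcommand{\W}{\mathsf W}
\newcommand{\K}{\mathsf K}
\newcommand{\Z}{\mathsf Z}
\newcommand{\N}{\mathsf N}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cHom}{\mathcal Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\sr}{sr}

\title[Rational equivalence of points in $K3^{[n]}$ type]{On rational equivalence of points on holomorphic symplectic varieties of $K3^{[n]}$ type}
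\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to each point of a projective holomorphic symplectic variety of $K3^{[n]}$ type a zero-cycle on a fixed surface, and prove that it is a complete invariant for rational equivalence. The theorem of Marian and Zhao on moduli spaces of stable objects thus extends to the whole deformation class. Conjectures of Voisin and of Martin and Vial follow for these varieties.
\end{abstract}

\maketitle

Rational equivalence of points is well understood on a moduli space of Bridgeland-stable objects on a K3 surface $X$. As conjectured in \cite{SYZ} and proved in \cite{MZ}, two objects have the same Chow class on the moduli space exactly when their second Chern classes agree in $CH_0(X)$. The criterion was extended to effective zero-cycles in \cite{MV}. In dimension $2n\geq 4$, however, these moduli spaces lie on countably many hypersurfaces in each twenty-dimensional family of polarized varieties of $K3^{[n]}$ type, and the very general member has no underlying K3 surface. Voisin \cite[\S 2.2]{V1} nonetheless conjectured that on any holomorphic symplectic variety, the class of a point is detected by the part of $CH_0$ which is visible on surfaces. We prove this for the entire deformation class.

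We work over $\mathbb C$, and Chow groups have rational coefficients. By Roitman's theorem \cite{Ro}, equalities between integral zero-cycles on the variety $Y$ below also hold over $\mathbb Z$.

\begin{theorem}
Let $Y$ be any projective holomorphic symplectic variety of $K3^{[n]}$ type, $n\geq 2$. There are a class $L\in CH^2(Y\times Y)$, a smooth projective surface $\Sigma$, not necessarily connected, and a morphism $i:\Sigma\to Y$ with the following properties. For $x\in Y$, set
$$L_x=L|_{x\times Y}\in CH^2(Y),\qquad c(x)=i^{\star}L_x\in CH_0(\Sigma).$$
\begin{itemize}
\item[(i)] For any two points $x,y\in Y$,
$$[x]=[y]\in CH_0(Y)\iff L_x=L_y\in CH^2(Y)\iff c(x)=c(y)\in CH_0(\Sigma).$$
\item[(ii)] More generally, $[x_1]+\dots+[x_d]=[y_1]+\dots+[y_d]$ in $CH_0(Y)$ if and only if
$$\sum_{s=1}^d c(x_s)^{\times k}=\sum_{s=1}^d c(y_s)^{\times k}\in CH_0(\Sigma^k)\quad\text{for } 1\leq k\leq \min(d,n).$$
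\item[(iii)] The Chow motive of $Y$ is a direct summand of a finite sum of Tate twists of the motives of $\Sigma,\Sigma^2,\dots,\Sigma^n$.
\end{itemize}
\end{theorem}

Let $F^\bullet$ be any filtration of Chow groups which is respected by correspondences and satisfies $F^{k+1}CH^k=0$, as a Bloch--Beilinson filtration must. By (ii), two effective zero-cycles of degree $d$ on $Y$ are rationally equivalent once their difference lies in $F^{2d+1}$. This is the conjecture of \cite{MV} for $Y$, and for $d=1$ it is Voisin's. The theorem itself is unconditional.

\vskip.1in

The implications from left to right are clear, since $x\mapsto L_x$ and $x\mapsto c(x)^{\times k}$ are induced by correspondences. For the converse, the argument of \cite{MZ} uses Markman's formula for the diagonal as a Chern class of the relative extension complex. It also uses that the Chern character of this complex factors through the K3 surface. We replace the K3 surface by a two-dimensional characteristic cycle of $Y$.

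Write the Chern roots of $T_Y$ as $\pm t_1,\dots,\pm t_n$, and set $s_a=e^{t_a}+e^{-t_a}-2$. Since
$$\sum_j y^j\ch\Omega^j_Y=\prod_{a=1}^n\left((1+y)^2+ys_a\right),$$
the elementary symmetric function of degree $n-1$ in the $s_a$ equals $\sum_{j=0}^{n-1}a_j\ch\Omega_Y^j$ for certain universal integers $a_j$. Therefore
\begin{equation}\label{beta}
\beta:=\td Y\cdot\sum_{j=0}^{n-1}a_j\ch\Omega^j_Y=(-1)^{n-1}c_{2n-2}(Y)+(\text{a zero-cycle}).
\end{equation}

\begin{proposition}\label{main}
There are a class $\kappa=\sum_l\kappa_l\in\bigoplus_l CH^l(Y\times Y)$, with $\kappa_0=2n-2$ and $\kappa_1=0$, and an integer $m\neq0$ such that
\begin{align}
c_{2n}(\kappa)&=\Delta,\label{diag}\\
\pr_{13\star}\left(\pr_{12}^{\star}\kappa\cdot\pr_2^{\star}\beta\cdot\pr_{23}^{\star}\kappa\right)&=m\,\kappa.\label{key}
\end{align}
Here $c_{2n}(\kappa)$ is the Chern class obtained by regarding $\kappa$ as a Chern character.
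\end{proposition}

Let us deduce the theorem. Take $L=\kappa_2$. By \eqref{beta} we can write $\beta=i_{\star}\gamma$, where $i:\Sigma\to Y$ is a disjoint union of desingularized surfaces in $Y$ and $\gamma\in CH^{\star}(\Sigma)$. Let $z$ be a zero-cycle of degree zero on $Y$. The class $\kappa_{\star}z$ has no components in codimension $0$ or $1$, so $i^{\star}\kappa_{\star}z=i^{\star}L_{\star}z$. Equation \eqref{key} gives
$$m\,\kappa_{\star}z=\kappa_{\star}(\beta\cdot\kappa_{\star}z)=\kappa_{\star}i_{\star}\left(\gamma\cdot i^{\star}L_{\star}z\right).$$
Fix $o\in Y$ and take $z=[x]-[o]$. We obtain correspondences $\Gamma_l\in CH^l(\Sigma\times Y)$, independent of $x$, such that
$$\kappa_l|_{x\times Y}=\kappa_l|_{o\times Y}+\Gamma_{l\star}\left(c(x)-c(o)\right),\qquad l\geq2.$$
By \eqref{diag}, $[x]$ is a polynomial in these classes, each monomial having at most $n$ factors. Expanding it, we find correspondences $P_k$ from $\Sigma^k$ to $Y$ with
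\begin{equation}\label{point}
[x]=\sum_{k=0}^nP_{k\star}\left(c(x)^{\times k}\right)\quad\text{for all }x\in Y.
\end{equation}
This proves (i), and (ii) for $d\geq n$. For $d<n$ we argue as in \cite{MV}. Under the symmetrized exterior product, $\bigoplus_kCH_0(\Sigma^k)^{\mathfrak S_k}$ is a commutative $\mathbb Q$-algebra in which $c(x)^k=c(x)^{\times k}$. By Newton's identities the first $d$ power sums of $d$ elements determine all the others, so \eqref{point} applies again.

For (iii) we follow \cite{Bu}. By \eqref{key}, each $\kappa_l$ is a sum of correspondences which factor through $\Sigma$. An intersection product of $k$ such correspondences factors through $\Sigma^k$. By \eqref{diag}, the identity of the motive of $Y$ therefore factors through a finite sum of Tate twists of the motives of the $\Sigma^k$, $1\leq k\leq n$.

\vskip.2in

It remains to prove Proposition \ref{main}. We first establish a categorical form of \eqref{key} on one moduli space of sheaves, and then show that it survives deformation. All functors on complexes are derived. We denote by $\langle P\rangle$ the smallest strictly full triangulated subcategory containing an object $P$.

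Let $X$ be a K3 surface with $\operatorname{Pic}X=\mathbb ZH\oplus\mathbb ZD$, where $H$ is nef and
$$H^2=2n-2,\qquad H\cdot D=1,\qquad D^2=-2n-2.$$
A class which is not a multiple of $H$, and has degree between $0$ and $2n-2$, has square less than $-2$. Thus $H$ is ample, every curve on $X$ has degree at least $2n-2$, and all members of $B=|H|\cong\mathbb P^n$ are integral. Let $\cC\to B$ be the universal curve and $\M\to B$ its compactified Jacobian of degree zero. This is a moduli space of stable sheaves on $X$, of $K3^{[n]}$ type. Since $H\cdot D=1$, there is a universal sheaf $\E$ on $\M\times X$.

For a complex $V$ on $\M$, define
$$\K(V)=\pr_{X\times X\,\star}\left(\E_1^{\vee}\otimes V\otimes\E_2\right)\in D^b(X\times X),$$
where $\E_1,\E_2$ are the two pullbacks of $\E$ to $\M\times X\times X$.

\begin{proposition}\label{surface}
For $0\leq j\leq n-1$, the complex $\K(\Omega^j_\M)$ belongs to $\langle\cO_\Delta\rangle$. The complex $\K(\cO_\M)$ is an iterated extension of $\cO_\Delta[-2],\cO_\Delta[-4],\dots,\cO_\Delta[-2n]$, each occurring once.
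\end{proposition}

The proof needs two lemmas. Fix $0\leq j\leq n-1$ and set $k=j+1$. Let $\N\subset X^{[j]}\times X^{[k]}$ be the nested Hilbert scheme, which is smooth of dimension $2k$. Let $\Z\subset\N\times B$ be the scheme of triples $\xi\subset\xi'\subset C$, and let $\M'\to B$ be the compactified Jacobian of degree $-k$. There are morphisms
$$\iota:\Z\to X^{[j]}\times\M',\quad(\xi,\xi',C)\mapsto(\xi,I_{\xi'/C}),\qquad\text{and}\qquad p:\Z\to X,$$
where $p$ records the support of $I_\xi/I_{\xi'}$.

\begin{lemma}\label{geometry}
The scheme $\Z$ is smooth of pure dimension $n+k$, the map $\iota$ is a closed embedding, and $p$ is smooth. The normal bundle of $\iota$ is $\Omega^1_{\Z/X}$.
\end{lemma}

\begin{proof}
Let $(\xi,F)$ lie in the image of $\iota$, let $C$ be the support of $F$, and put $I=I_{\xi/C}$. Every nonzero map $F\to I$ is injective with cokernel of length one. The scheme-theoretic fibre of $\iota$ is thus the space of lines in $\Hom(F,I)$. Suppose that it contains a pencil. On $C\times\mathbb P^1$ we then have an exact sequence
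$$0\to F\boxtimes\cO(-1)\to I\boxtimes\cO\to\mathcal R\to0,$$
in which $\mathcal R$ is a line bundle on the graph of a morphism $\nu:\mathbb P^1\to C$. Pushing forward to $C$ gives $I\cong\nu_{\star}\mathcal R$. As $I$ has rank one, $\nu$ is the normalization. The ideal $I$ is then a module over $\nu_{\star}\cO_{\mathbb P^1}$, so it is contained in the conductor. On a rational Gorenstein curve of arithmetic genus $n$, the conductor has colength $n$. This contradicts $j<n$. All nonempty fibres of the proper map $\iota$ are therefore reduced points, and $\iota$ is a closed embedding.

For any flat family of sheaves on $X$, the trace of the Yoneda product of Kodaira--Spencer classes defines an alternating form on each Zariski tangent space of the base \cite[Chapter 10]{HL}. This form is additive in short exact sequences of families, because the trace is. It is symplectic on $X^{[j]}$, on $\M'$ and on $X$. Apply additivity to the families over $\Z$ given by
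$$0\to\cO_X(-C)\to I_{\xi'}\to I_{\xi'/C}\to0,\qquad 0\to I_{\xi'}\to I_\xi\to I_\xi/I_{\xi'}\to0.$$
Since $\cO_X(-C)$ is rigid, we obtain symplectic forms $\omega$ on $X^{[j]}\times\M'$ and $\sigma_X$ on $X$ such that $\iota^{\star}\omega=p^{\star}\sigma_X$ on every Zariski tangent space $T_z\Z$.

Now $\Z$ is cut out of $\N\times B$ by a section of a bundle of rank $k$, so $\dim_z\Z\geq n+k$. The ambient space $X^{[j]}\times\M'$ has dimension $2(n+j)$. Consequently
$$2\geq\operatorname{rank}\,(\omega|_{T_z\Z})\geq2\dim T_z\Z-2(n+j)\geq2,$$
and equality holds throughout. Thus $\Z$ is smooth of dimension $n+k$ and coisotropic, and $p$ is a submersion with $T_{\Z/X}=(T_\Z)^{\perp}$. The form $\omega$ identifies the normal bundle with the dual of $(T_\Z)^\perp$.
\end{proof}

Let $X^{[l]}\xleftarrow{\psi}\mathsf I_l\xrightarrow{\phi}X^l$ be the isospectral Hilbert scheme. By \cite{BKR}, \cite{Ha} (see \cite{Kr} for this direction), the functor
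$$\Theta_l=(\psi_{\star}\phi^{\star})^{\mathfrak S_l}:D^b_{\mathfrak S_l}(X^l)\to D^b(X^{[l]})$$
is an equivalence. We use the same symbol for a Fourier--Mukai functor and for its product with the identity of any further factors. Set
$$\Q_l=\Theta_l\left(\E^{\boxtimes l}\otimes\operatorname{sgn}\right)\quad\text{on }X^{[l]}\times\M.$$

\begin{lemma}\label{fourier}
There is a Fourier--Mukai equivalence $\mathfrak F:D^b(\M')\to D^b(\M)$ which carries a line bundle on the subvariety $(\iota,p):\Z\hookrightarrow X^{[j]}\times\M'\times X$ to the complex $\Q_j\otimes\E$ on $X^{[j]}\times\M\times X$.
\end{lemma}

\begin{proof}
Identify $\M'$ with $\M$ by $F\mapsto\cHom_C(F,\cO_C)(-kD)$. Arinkin \cite[Theorems A and C, in families]{Ar} constructs a Poincar\'e sheaf $\mathsf P$ on $\M'\times_B\M$. It is flat with Cohen--Macaulay fibres over each factor, and is the kernel of an equivalence. Let $\alpha:\cC^{[k]}\to\M'$ be the map $(\xi',C)\mapsto I_{\xi'/C}$ on the relative Hilbert scheme. We claim that for some line bundle $\mathcal N$ on $\M$,
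\begin{equation}\label{arinkin}
\Q_k\cong(\alpha\times1)^{\star}\mathsf P\otimes\left(\det\cO^{[k]}\boxtimes\mathcal N\right)\quad\text{on }\ \cC^{[k]}\times_B\M\subset X^{[k]}\times\M.
\end{equation}
This is how $\mathsf P$ is constructed when $k$ is large, and the comparison works for every $k$. Indeed, $\Q_k$ is a Cohen--Macaulay sheaf with support $\cC^{[k]}\times_B\M$ by \cite[Proposition 4.1 and Lemma 2.1]{Ar}. So is the right-hand side, because $\cC^{[k]}$ is a local complete intersection. Where $\xi'$ lies in the smooth locus of $C$, the sheaf $\Q_k$ is the line bundle with fibre $\det H^0(F|_{\xi'})$ at $(\xi',F)$, by \cite[\S4.2]{Ar}. On the same open set, the formula
$$\mathsf P_{(G,F)}=\det R\Gamma(G\otimes F)\otimes\det R\Gamma(\cO_C)\otimes\det R\Gamma(G)^{-1}\otimes\det R\Gamma(F)^{-1},$$
with $G=\cO_C(\xi'-kD)$, gives $\det H^0(F|_{\xi'})\otimes\det H^0(\cO_{\xi'})^{-1}$ up to a line bundle from $\M$. The complement of this open set has codimension at least two, since the general curve in $B$ is smooth and each $C^{[k]}$ is irreducible \cite{AIK}. The isomorphism therefore extends, proving \eqref{arinkin}.

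Let $\mathfrak F$ be the equivalence with kernel $\mathsf P\otimes\mathcal N$. As $\mathsf P$ is flat over $\M'$, formula \eqref{arinkin} says that $\Q_k=\mathfrak F(\mathcal L)$ for a line bundle $\mathcal L$ on $\cC^{[k]}\subset X^{[k]}\times\M'$.

Next consider the projections $a:\N\to X^{[k]}$ and $b:\N\to X^{[j]}\times X$. Haiman \cite[\S3.8]{Ha} shows that the natural map $g:\N\times_{X^{[j]}}\mathsf I_j\to\mathsf I_k$ satisfies $Rg_{\star}\cO=\cO$; the statement is \'etale local on the surface. Together with flat base change, this gives
$$\Theta_k\circ\operatorname{Ind}_{\mathfrak S_j}^{\mathfrak S_k}=a_{\star}b^{\star}\circ\Theta_j,\qquad\text{hence by adjunction}\qquad\Theta_j\circ\operatorname{Res}=b_{\star}a^!\circ\Theta_k.$$
Applying the second identity to $\E^{\boxtimes k}\otimes\operatorname{sgn}$, we get
$$\Q_j\otimes\E=b_{\star}a^!\Q_k=\mathfrak F(b_{\star}a^!\mathcal L).$$
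Finally, $\cC^{[k]}\subset X^{[k]}\times B$ and $\Z\subset\N\times B$ are the zero schemes of a section of a rank $k$ bundle and of its pullback. Both have the expected dimension, by Lemma \ref{geometry}. The maps $a$ and $\cC^{[k]}\to X^{[k]}$ are thus Tor-independent, and $b_{\star}a^!\mathcal L$ is a line bundle on $\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surface}]
Set $V_j=\pr_{\M\star}\cHom(\Q_j,\Q_j)$. By the projection formula, $\K(V_j)$ is the pushforward to $X\times X$ of $\cHom(\Q_j\otimes\E_1,\Q_j\otimes\E_2)$. This pushforward is unchanged by the equivalence $\mathfrak F$. By Lemma \ref{fourier}, we may therefore replace the two arguments by line bundles on the two copies of $\Z\times X$ embedded in $X^{[j]}\times\M'\times X\times X$ by
$$(z,x)\mapsto(\iota z,pz,x)\qquad\text{and}\qquad(z,x)\mapsto(\iota z,x,pz).$$
By Lemma \ref{geometry}, these meet cleanly along a copy of $\Z$ lying over the diagonal of $X\times X$. The intersection has normal bundle $p^{\star}T_X$ in each of them, the excess bundle is $\Omega^1_{\Z/X}$, and the two line bundles agree on it. Since $\det T_X$ is trivial, the local Ext sheaf in degree $u+2$ is $\Omega^u_{\Z/X}$ \cite[Appendix A]{CKS}. Hence $\K(V_j)$ is an iterated extension of the objects
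$$\Delta_{\star}\left(R^wp_{\star}\Omega^u_{\Z/X}\right)[-u-w-2].$$
The map $p$ is smooth and projective, and $X$ is simply connected. By the theorem of the fixed part, its variations of Hodge structure are constant, so the bundles $R^wp_{\star}\Omega^u_{\Z/X}$ are trivial. Thus $\K(V_j)\in\langle\cO_\Delta\rangle$. For $j=0$ we have $V_0=\cO_\M$, and $p$ is the $\mathbb P^{n-1}$-bundle $\cC\to X$. This proves the second assertion.

Since $\Theta_j$ is an equivalence, the K\"unneth formula identifies $V_j$ with the $j$th symmetric power of $\pr_{\M\star}\cHom(\E,\E)$. The latter has cohomology sheaves $\cO_\M$, $T_\M\cong\Omega^1_\M$, $\cO_\M$ in degrees $0,1,2$. The cohomology sheaves of $V_j$ are therefore direct sums of bundles $\Omega^u_\M$ with $u\leq j$, and $\Omega^j_\M$ occurs exactly once. The first assertion follows by induction on $j$.
\end{proof}

\vskip.1in

We now eliminate the surface from the statement. Define integers $m_j$ and $m$ by
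$$[\K(\Omega^j_\M)]=-m_j[\cO_\Delta]\ \text{ in } K\text{-theory},\qquad m=\sum_{j=0}^{n-1}a_jm_j.$$
Let $r=2n-2$. Let $Y$ be projective of $K3^{[n]}$ type, and let $\theta$ be a $\mu_r$-gerbe on $Y$ whose class lifts to $H^2(Y,\mathbb Z)$. We consider perfect complexes $\W$ of rank $r$ on $Y\times Y$, twisted by $\theta\boxtimes\theta^{-1}$. The Chern character $\ch\W\in CH^{\star}(Y\times Y)$ is taken on the gerbe; it is the $r$th root of the Chern character of the untwisted complex $\W^{\otimes r}$. For a vector bundle $V$ on $Y$, the convolution
$$\W*V*\W=\pr_{13\star}\left(\pr_{12}^{\star}\W\otimes\pr_2^{\star}V\otimes\pr_{23}^{\star}\W\right)$$
is defined, and has the same twist as $\W$. We call $\W$ \emph{admissible} if $\ch_1\W=0$ and the following hold.
\begin{itemize}
\item[(A)] The complex $\W$ has Tor-amplitude in $[-1,1]$, and the sheaves $\mathcal H^1(\W)$ and $\mathcal H^1(\W^{\vee})$ are line bundles on the diagonal.
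\item[(B)] We have $\Hom(\W,\W)=\mathbb C$, and $\Ext^l(\W,\W)=0$ for $l$ negative or odd. The semiregularity map $\sr:\Ext^2(\W,\W)\to HH_{-2}$ is injective. The cohomology class of $\ch\W$ is fixed by a finite index subgroup of the monodromy group of $Y$, acting diagonally.
\item[(C)] For $0\leq j\leq n-1$, the complex $\W*\Omega^j_Y*\W$ lies in $\langle\W\rangle$ and has class $m_j[\W]$.
\end{itemize}

If $\W$ is admissible, then $\kappa=\ch\W$ satisfies \eqref{diag} and \eqref{key}. Indeed, \eqref{key} follows from (C) and \eqref{beta} by Grothendieck--Riemann--Roch. For \eqref{diag} we use \cite[Lemma 4]{M1}, which is also the main tool of \cite{MZ}. It states that an untwisted complex of rank $2n-2$ on a smooth projective variety, which satisfies (A) with a smooth subvariety of codimension $2n$ in place of the diagonal, has $c_{2n}$ equal to the class of that subvariety. Pull $\W$ back to a Severi--Brauer variety over $Y\times Y$ carrying a line bundle $\mathcal L$ with the same twist. For every integer $s$, the lemma shows that $c_{2n}(\W\otimes\mathcal L^{rs-1})$ is the pullback of $\Delta$. This identity is polynomial in $s$, so it also holds for $s=1/r$. Pullback to a Severi--Brauer variety is injective on Chow groups, and \eqref{diag} follows.

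\begin{lemma}\label{start}
The variety $\M$ carries an admissible complex, and $m\neq0$.
\end{lemma}

\begin{proof}
Let $\Phi,\Phi':D^b(X)\to D^b(\M)$ have kernels $\E$ and $\E^{\vee}$. Set
$$\Xi=\Phi'\boxtimes\Phi:D^b(X\times X)\to D^b(\M\times\M),\qquad\W=\Xi(\cO_\Delta)[1].$$
This is the relative extension complex of \cite{M1}, \cite{MZ}, where (A) is verified. Duality exchanges the two factors, so $\det\W=\lambda^{-1}\boxtimes\lambda$ for a line bundle $\lambda$ on $\M$. We take for $\theta$ the gerbe of $r$th roots of $\lambda$, and tensor $\W$ with $\lambda^{1/r}\boxtimes\lambda^{-1/r}$ to achieve $\ch_1=0$. Apart from the monodromy condition, (A)--(C) are insensitive to this operation.

Condition (C) follows from Proposition \ref{surface}, because $\W*V*\W$ is obtained by applying $\Xi[2]$ to the transpose of $\K(V)$.

The monodromy invariance of the normalized Chern character is proved in \cite[\S3]{M3} for moduli of sheaves of positive rank. This covers $\M$. Indeed, for $l\gg0$ an autoequivalence of $D^b(X)$, which does not change $\W$, sends each $F\in\M$ to the kernel of $H^0(F(lH))\otimes\cO_X\to F(lH)$. The dual of this bundle has determinant $H$, is generically generated by its sections, and has no nonzero map to $\cO_X$. Each of its nonzero torsion-free quotients therefore has a nontrivial effective determinant, of degree at least $H^2$. Hence the bundle is slope stable.

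Next, the kernels of $\Phi^R\Phi$ and $\Phi'^R\Phi'$, where $R$ denotes the right adjoint, are $\K(\cO_\M)[2]$ up to transposition. By Proposition \ref{surface}, $\Xi^R\Xi(\cO_\Delta)$ is an iterated extension of the objects $\cO_\Delta[-2u-2w]$, $0\leq u,w<n$. The space $HH^{\star}(X)=\Ext^{\star}(\cO_\Delta,\cO_\Delta)$ has dimensions $1,22,1$ in degrees $0,2,4$, and vanishes otherwise. It follows that $\Ext^{\star}(\W,\W)$ lies in even nonnegative degrees, with dimension $1$ in degree zero and $24$ in degree two.

To prove semiregularity, it suffices to find $24$ classes with independent images under $\sr$. We identify Hochschild homology with cohomology, compatibly with Fourier--Mukai functors \cite{MS}. The maps $\Phi_{\star}$ and $\Phi'_{\star}$ are injective on $H^{\star}(X,\mathbb C)$, since composition with the adjoint is multiplication by $n$. Let $A$ and $A'$ be their images. The Mukai vector $v(\W)$ is then a nondegenerate tensor in $A'\otimes A$.

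For $\eta\in HH^2(X)$, functoriality \cite[\S2.1]{Pe} gives $\sr(\Xi\eta)=\pm\,\Xi_{\star}\sr(\eta)\in A'\otimes A$. This is nonzero for $\eta\neq0$, because $HH^2(X)$ acts faithfully on $HH_{\star}(X)$. The two remaining classes come from a generator $\bar\sigma$ of $H^2(\M,\cO)$ on either factor. Their images are
$$(\bar\sigma\otimes1)\cdot v(\W)\qquad\text{and}\qquad(1\otimes\bar\sigma)\cdot v(\W).$$
The space $A$ lies in $\bigoplus_{|u-w|\leq2}H^{u,w}(\M)$. It also contains a class of nonzero rank, namely $v(\Phi(F^{\vee}))$ for $F\in\M$. As $n\geq2$, we have $\bar\sigma^nA\not\subset A$, hence $\bar\sigma A\not\subset A$. Likewise $\bar\sigma A'\not\subset A'$. Projecting to $H^{\star}(\M)\otimes(H^{\star}(\M)/A)$ and to $(H^{\star}(\M)/A')\otimes H^{\star}(\M)$ shows that all $24$ images are independent. This proves (B).

Finally, Grothendieck--Riemann--Roch gives
$$\pr_{X\times X\,\star}\left(\ch\E_1^{\vee}\cdot\beta\cdot\ch\E_2\right)=-m\ch\cO_\Delta.$$
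Pair both sides with $\sigma_X\otimes\bar\sigma_X$. The class $\pr_{\M\star}(\ch\E\cdot\sigma_X)$ vanishes in degree zero, and in degree two it is a symplectic form $\sigma$ on $\M$ \cite[Chapter 10]{HL}. By \eqref{beta},
$$m\int_X\sigma_X\bar\sigma_X=\pm\int_\M c_{2n-2}(\M)\,\sigma\bar\sigma.$$
The last integral is the Beauville--Bogomolov pairing $(\sigma,\bar\sigma)\neq0$ times the Fujiki constant of $c_{2n-2}$. By \cite[Theorem 4.2]{COT}, that constant is the coefficient of $q^n$ in
$$\Big(\sum_{u,w\geq1}u^2w\,q^{uw}\Big)\prod_{l\geq1}(1-q^l)^{-24},$$
which is positive. Hence $m\neq0$.
\end{proof}

\begin{lemma}\label{open}
Let $\cY\to T$ be a smooth projective family over a smooth variety, and let $\W_0$ be an admissible complex for the fibre $\cY_0$. Over an \'etale neighbourhood $U$ of $0$, it extends to a twisted perfect complex $\W$ on $\cY_U\times_U\cY_U$ all of whose fibres are admissible.
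\end{lemma}

\begin{proof}
After an \'etale base change, $\theta$ extends to the family, and $\ch\W_0$ extends to a global flat section of the relative cohomology, which is then everywhere of Hodge type. We apply the semiregularity theorem of \cite{BF}, \cite{Pr}, in the twisted form of \cite[Theorem 4.1 and \S3.2]{Pe}. It states that the stack of twisted perfect complexes is smooth over $T$ at any semiregular complex, without negative self-extensions, whose Chern character extends in this way. We obtain $\W$ over a connected \'etale neighbourhood $U$, which we shrink as needed. The conditions on the Chern character hold on all fibres.

For (B), the odd and negative Ext groups vanish on nearby fibres by semicontinuity. The even ones thus form vector bundles on $U$, compatibly with base change. The semiregularity map is a map of vector bundles which is injective at $0$, hence nearby.

For (A), the condition on Tor-amplitude is open. Near a point of the diagonal of $\cY_0$, the complex $\W$ has the form $\cO\to\cO^{2n}\to\cO$. On the central fibre, the entries of the second map generate the ideal of the diagonal. Therefore $\mathcal H^1(\W)$ is a line bundle on a subscheme which is smooth over $U$ and has the diagonal as central fibre. Since $H^0(T_{\cY_0})=0$, the relative Hilbert scheme is unramified over $U$ at that point. The subscheme is consequently the relative diagonal. The same argument applies to $\W^{\vee}$.

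For (C), note first that by (B) the category $\langle\W_t\rangle$ has a bounded t-structure whose heart consists of the objects $\W_t^{\oplus s}$. In particular it is closed under direct summands \cite{LC}. Suppose that $G\in\langle\W_0\rangle$ lies in degrees $\geq u$ for this t-structure. Since $\Ext^1(\W_0,\W_0)=0$, the evaluation map $R\Hom(\W_0,G)\otimes\W_0\to G$ is bijective on cohomology objects of degree $\leq u$, and injective in degree $u+1$. Its cone thus lies in degrees $\geq u+1$.

Let $f:\cY_U\times_U\cY_U\to U$ be the projection, and define
$$G^0=\W*\Omega^j_{\cY_U/U}*\W,\qquad G^{l+1}=\operatorname{cone}\left(f^{\star}f_{\star}\cHom(\W,G^l)\otimes\W\to G^l\right).$$
These constructions commute with restriction to fibres. By the previous paragraph, $\Hom(G^0_0,G^l_0)=0$ for a large $l$. By semicontinuity, $\Hom(G^0_t,G^l_t)=0$ for $t$ near $0$. The natural map $G^0_t\to G^l_t$ is then zero, so $G^0_t$ is a direct summand of its shifted cone. That cone lies in $\langle\W_t\rangle$ by construction. Hence $G^0_t\in\langle\W_t\rangle$. Its class is a multiple of $[\W_t]$, and comparing ranks shows that the multiple is $m_j$.
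\end{proof}

One more deformation reaches every polarization type.

\begin{lemma}\label{reach}
Every projective variety $Y$ of $K3^{[n]}$ type is a fibre of a smooth projective family, over a smooth connected variety, in which some fibre carries an admissible complex.
\end{lemma}

\begin{proof}
Let $\Lambda=H^2(\M,\mathbb Z)$, with the Beauville--Bogomolov pairing, and fix a primitive ample class $h_1\in\Lambda$. By Lemmas \ref{start} and \ref{open}, $\M_t$ carries an admissible complex for all $t$ near $0$ in the polarized deformation space $\Def(\M,h_1)$. Let $h_0\in\Lambda$ be a parallel transport of an ample class on $Y$. A parallel transport operator which takes an ample class to an ample class is realized by a polarized deformation \cite[Corollary 7.4]{M2}. It therefore suffices to find such a $t$, and a monodromy translate $h_2$ of $h_0$ which is ample on $\M_t$. The two polarized varieties then lie in one component of the smooth moduli stack, and a Hilbert scheme provides the family.

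Let $e\in\Lambda$ be the pullback of the hyperplane class of $B$, so that $(e,e)=0$ and $(e,h_1)>0$. The monodromy group has finite index in $O(\Lambda)$ \cite{M2}. We may thus assume that $(h_0,e)\neq0$ and that $h_0$ is not in the rational span of $h_1,e$. Choose $a\in e^{\perp}$ with $(a,a)(h_0,e)<0$, such that $h_0$ is not in the rational span of $h_1,e,a$. Choose $\ell\in\Lambda$ orthogonal to $h_1,e,a$, with $I=(\ell,h_0)>0$. For sufficiently divisible $u$, the $u$th power of the Eichler transvection attached to $e$ and $a$ is a monodromy operator. It sends $h_0$ to
$$h_2=h_0+u(h_0,e)\,a-u(h_0,a)\,e-\tfrac{u^2}{2}(a,a)(h_0,e)\,e.$$
As $u\to\infty$, the class $h_2/u^2$ tends to a positive multiple of $e$. In particular $(h_1,h_2)\to+\infty$.

Let $\sigma_t$ be the period of $\M_t$. The function $(\sigma_t,e)$ on $\Def(\M,h_1)$ vanishes at $0$ with nonzero differential. For large $u$, the function $(\sigma_t,h_2)$ therefore has zeros arbitrarily close to $0$. At a very general such zero, $NS(\M_t)_{\mathbb Q}$ is spanned by $h_1$ and $h_2$, and $h_2$ lies in the positive cone.

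Suppose that $h_2$ is not ample on $\M_t$. By the description of the Mori cone in \cite{BHT}, there is a class $\delta\in NS(\M_t)$ with
$$-c_n\leq(\delta,\delta)<0,\qquad(\delta,h_1)>0\geq(\delta,h_2),$$
where the constant $c_n$ depends only on $n$. Write $\delta=-xh_1+yh_2$. The numbers $x,y$ are nonzero of the same sign because $(\delta,\delta)<0$, and the two other inequalities force them to be positive. Pairing with $\ell$ gives $Iy\in\mathbb Z$. Then $Ix\in\mathbb Z$ as well, since $h_1$ is primitive. For large $u$ we get
$$c_n\geq x(\delta,h_1)-y(\delta,h_2)\geq\frac{(\delta,h_1)-(\delta,h_2)}{I}\geq\frac{2(h_1,h_2)-(h_1,h_1)-(h_0,h_0)}{I^2}.$$
The right-hand side tends to infinity with $u$. Hence $h_2$ is ample once $u$ is large.
\end{proof}

We can now prove Proposition \ref{main}. Take the family $\cY\to T$ of Lemma \ref{reach}, and the complex $\W$ over $U\to T$ given by Lemma \ref{open}. Choose a smooth connected curve $T'\to T$ with a point $t'$ over the parameter of $Y$, such that $T'\setminus\{t'\}\to T$ lifts to $U$. Extend the pullback of $\ch\W$ to a cycle on $\cY_{T'}\times_{T'}\cY_{T'}$ by taking closures, and let $\kappa$ be its restriction to the fibre $Y\times Y$ over $t'$. All the identities of Proposition \ref{main} hold on the other fibres. The locus where a relative cycle vanishes is a countable union of closed subsets \cite[Chapter 3]{V2}, so they hold over $t'$ as well. This completes the proof of the proposition and of the theorem. \qed

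\vskip.2in

\begin{remark}
The twisted extension sheaf was deformed to all varieties of $K3^{[n]}$ type by Markman \cite{M3}, and $L$ lifts his cohomology class $\kappa_2$. Charles and Markman \cite{CM} used these classes to prove the standard conjectures, and Shen and Vial \cite{SV} used them to study Chow rings when $n=2$. The case $j=0$ of Proposition \ref{surface} goes back to Addington \cite{Ad} and to Markman and Mehrotra \cite{MM} for Hilbert schemes; the latter also deform the extension complex and its convolution square. For compactified Jacobians it is due to Addington, Donovan and Meachan \cite{ADM}, whose use of Arinkin's equivalence and the Abel--Jacobi embedding is the model for Lemmas \ref{geometry} and \ref{fourier}. For moduli spaces of stable objects, part (iii) of the theorem is due to B\"ulles \cite{Bu}, with the K3 surface in place of $\Sigma$.

The new ingredient here is the insertion of $\Omega^j$ for all $j\leq n-1$. This is what places a cycle of dimension two in the middle of \eqref{key}.
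\end{remark}

\begin{remark}
The range of $j$ in Proposition \ref{surface} is optimal. If the statement held for $j=n$, it would hold for all $j$, since $\Omega^j_\M\cong\Omega_\M^{2n-j}$. However, $\sum_j(-1)^j\ch\K(\Omega^j_\M)$ is a nonzero multiple of $\ch F^{\vee}\otimes\ch F$ in cohomology, for $F\in\M$, and so is not a multiple of $\ch\cO_\Delta$.

The proof also gives a numerical check. The class of $\K(V_j)$ is $[\cO_\Delta]$ times the Euler characteristic of a fibre of $p$. These Euler characteristics are $2,26$ for $n=2$, and $3,50,374$ for $n=3$. They yield $|m|=30$ and $|m|=480$, which are the Fujiki constants of $c_{2n-2}$ given by \cite{COT}.
\end{remark}

\begin{remark}
By \eqref{point}, the correspondences $x\mapsto c(x)^{\times k}$ embed $CH_0(Y)$ as a direct summand of $\bigoplus_{k=0}^nCH_0(\Sigma^k)$. We do not determine the image, and we do not obtain the multiplicative splitting of the Chow ring predicted by Beauville and Voisin. Our argument also says nothing about Voisin's conjecture for the other deformation types.
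\end{remark}

\end{document}
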